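\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newcommand{\Cant}{{}^{\omega}2}
\newcommand{\Baire}{{}^{\omega}\omega}
\newcommand{\Inc}{[\omega]^{\omega}}
\newcommand{\rest}{\mathbin{\restriction}}
\newcommand{\Av}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Similarity of Hilbert space operators]{Similarity of Hilbert space
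operators is a complete analytic equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Borel reducibility, analytic quasi-orders, invariant universality,
similarity, nilpotent operators, interlacing graphs}
\subjclass[2020]{03E15, 47A65}

\begin{abstract}
We determine the complexity of classifying the bounded operators on a
separable Hilbert space up to similarity. Every analytic equivalence relation
is Borel reducible to similarity, and this is already true for operators with
$T^3=0$. Thus similarity, unlike unitary equivalence, is not Borel, and some
similarity orbits are not Borel. We prove more precisely that both similarity
and the quasi-order of being similar to a direct summand are invariantly
universal when paired with unitary equivalence.
\end{abstract}

\maketitle

\section{Introduction}

For quasi-orders $R$ and $R'$ on standard Borel spaces, $R\leq_B R'$ means that
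some Borel map $f$ satisfies $x\,R\,y\iff f(x)\,R'\,f(y)$ for all $x,y$, and
$R\sim_B R'$ means that there are such reductions in both directions. We write
$E_R$ for $R\cap R^{-1}$. An analytic quasi-order is \emph{complete} if all
analytic quasi-orders reduce to it, and likewise for equivalence relations.

The first natural complete relations were found by Louveau and Rosendal
\cite{LR}. Ferenczi, Louveau and Rosendal \cite{FLR} added isomorphism of
separable Banach spaces to the list. Starting from a theorem of Friedman and
Motto Ros \cite{FM}, Camerlo, Marcone and Motto Ros \cite{CMM} isolated a
stronger property.

\begin{defin}[\cite{CMM}]
Let $Q$ be an analytic quasi-order and $E\subseteq Q$ an analytic equivalence
relation. The pair $(Q,E)$ is \emph{invariantly universal} if each analytic
quasi-order is Borel bireducible with $Q\rest\BB$ for some $E$-invariant Borel
set $\BB$. When $Q$ is an equivalence relation, this is required only of
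analytic equivalence relations.
\end{defin}

The method of \cite{CMM} is to turn the normal trees of \cite{LR} into objects
which are pairwise $E$-inequivalent and so rigid that, by a theorem of Luzin,
their $E$-saturation is Borel. Here we apply this method to a problem not
considered there, one for which completeness itself has to be established.

Two bounded operators $T,T'$ on $\ell^2$ are \emph{similar}, $T\approx T'$, if
$XT=T'X$ for some bounded invertible $X$. They are \emph{unitarily equivalent},
$T\cong T'$, if $X$ can be taken unitary. In finite dimension the Jordan form
classifies operators up to similarity. Finding complete similarity invariants
in infinite dimension is a basic and long-standing problem of operator theory;
see \cite{JW} for an account and for solutions in special classes.

For unitary equivalence, descriptive set theory gives both an upper and a lower
bound. The relation is Borel, by work of Hjorth and T\"ornquist \cite{HT} and
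of Ding and Gao \cite{DG}. It is not classifiable by countable structures, even
on self-adjoint operators, by Kechris and Sofronidis \cite{KS}. The latter
result applies to similarity as well, because similar normal operators are
unitarily equivalent. Moreover, the similarity criterion for weighted shifts
\cite{Sh} yields a reduction of the complete $K_\sigma$ equivalence relation of
\cite{Ro} to $\approx$. Both lower bounds are Borel relations, and to our
knowledge it has remained open whether similarity is Borel.

We show that it is as complicated as its definition allows. Write
$T\preceq T'$ if $T'$ is similar to $T\oplus T''$ for some operator $T''$. Our
main result, Theorem~\ref{main}, says that $(\preceq,\cong)$ and
$(\approx,\cong)$ are invariantly universal, and remain so on operators with
$T^3=0$. In particular \emph{similarity is a complete analytic equivalence
relation}. The exponent $3$ is optimal (Remark~\ref{square}). By contrast,
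nilpotent operators do have a Jordan form up to quasi-similarity \cite{ADF}.

The intertwiners between two operators form a linear space whose balls are
weakly compact. So we cannot code a graph and expect similarities to permute
its vertices. What we use instead is that a weak limit of similarities may fail
to be bounded below. From an analytic quasi-order $R$ we build a countable
pseudometric space, and we attach to each real $x$ a system of weights on it.
A witness for $x\,R\,y$ gives a Lipschitz field of unit vectors which carries
the weights of $x$ to those of $y$. If there is no witness, the space contains
an interlacing graph of transfinite type on which no such field can exist.

Several ingredients come from earlier work. Passing from a quasi-order to an
isomorphism relation by Pe\l czy\'nski's decomposition method is the strategy of
\cite{FLR}. Counting multiples of a witness is in the spirit of Rosendal's
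reduction of analytic equivalence relations to ideals \cite{Ro}. Interlacing
graphs and the weak limit argument of Lemma~\ref{weak} are Kalton's \cite{Ka};
metric spaces indexed by families of transfinite rank are used for related
purposes in \cite{BLMS}. The last step of the proof is that of
\cite[Theorem 4.2]{CMM}.

After the preliminaries, Section~\ref{potentials} constructs the pseudometric
space and Section~\ref{operators} the operators. The main theorem is proved in
Section~\ref{secmain}. The last two sections contain consequences and
questions.

\section{Some preliminaries and notation}

The length of a finite sequence $s$ is $|s|$. Sequences of natural numbers of
the same length, finite or infinite, are added and compared coordinatewise. The
set of branches of a tree $S$ is $[S]$. We use the following normal form.

\begin{proposition}[{\cite[Theorem 2.4]{LR}}]\label{normal}
For every analytic quasi-order $R$ on $\Cant$ there is a tree $S$ on
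$2\times2\times\omega$ such that:
\begin{enumerate}[i)]
\item $x\,R\,y$ if and only if $(x,y,w)\in[S]$ for some $w\in\Baire$;
\item if $(u,v,s)\in S$ and $s\leq t$, then $(u,v,t)\in S$;
\item $(u,u,s)\in S$ whenever $|u|=|s|$;
\item if $(u,v,s),(v,v',t)\in S$, then $(u,v',s+t)\in S$.
\end{enumerate}
\end{proposition}

We denote by $\Inc$ the space of strictly increasing sequences
$\bn=(n_l)_{l\in\omega}$, with the topology inherited from $\Baire$. A pair
$\bn,\bn'$ is \emph{interlaced} if $n_0<n'_0<n_1<n'_1<\dotsb$.

Hilbert spaces are complex and separable, and operators are bounded. The unit
vectors of $\ell^1$ and $\ell^2$ spaces are written $\delta_k$. With the Borel
sets of the weak operator topology, $B(\ell^2)$ is a standard Borel space on
which products and adjoints are Borel.

Let $\bA=(A_k)_{k\in\omega}$ and $\bA'=(A'_k)_{k\in\omega}$ be sequences of
operators. An \emph{intertwiner} from $\bA$ to $\bA'$ is an operator $X$ with
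$XA_k=A'_kX$ for all $k$. We write $\bA\preceq\bA'$ if there are intertwiners
$X$ from $\bA$ to $\bA'$ and $X'$ from $\bA'$ to $\bA$ with $X'X=1$. For single
operators this agrees with the definition in the introduction: $XX'$ is an
idempotent commuting with $T'$, and we may take for $T''$ the restriction of
$T'$ to $\ker X'$. In particular $\preceq$ and $\approx$ are analytic.

\begin{lemma}\label{pel}
If $T\approx T\oplus T$, $T'\approx T'\oplus T'$ and $T\preceq T'\preceq T$,
then $T\approx T'$.
\end{lemma}

\begin{proof}
We have $T'\approx T\oplus T''\approx T\oplus T\oplus T''\approx T\oplus T'$,
and symmetrically $T\approx T'\oplus T$.
\end{proof}

\section{Construction of interlacing families}\label{potentials}

In this section and the next, $R$ is a fixed analytic quasi-order on $\Cant$
and $S$ is a tree as in Proposition~\ref{normal}.

\begin{defin}
A \emph{potential} is a pair $(h,\lambda)$, where $h\in{}^m\omega$ for some
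$m\geq1$, the function $\lambda\colon\Cant\to\omega$ depends only on the first
$m$ coordinates, and
\[
(z\rest m,z'\rest m,h)\in S\ \Longrightarrow\ \lambda(z')\leq\lambda(z)+1 .
\]
Let $\Av$ be the countable set of non-empty finite lists of potentials. For
$a\in\Av$, let $\lambda_a$ be the mean of the functions $\lambda$ in the list.
The \emph{floor} $\fl(a)$ is the least entry of any sequence $h$ in the list.
\end{defin}

Given a branch $b=(z,z',w)\in[S]$ and a potential $(h,\lambda)$, we define a
vector $\pi^b(h,\lambda)\in\ell^1(\omega)$. It is $0$ if
$\lambda(z')\leq\lambda(z)+1$. Otherwise $w\rest|h|\not\leq h$ by ii), and we
put
\[
\pi^b(h,\lambda)=\bigl(\lambda(z')-\lambda(z)-1\bigr)\,\delta_{w(j)},
\qquad\text{$j$ least with $w(j)>h(j)$}.
\]
For $a\in\Av$, let $p^b_a$ be the mean of these vectors over the list $a$. It
is non-negative, and
\begin{equation}\label{mass}
p^b_a(k)=0\ \text{ for }k\leq\fl(a),\qquad
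\|p^b_a\|_1\geq\lambda_a(z')-\lambda_a(z)-1 .
\end{equation}
We give $\Av$ the pseudometric
\[
d(a,a')=\sup_{z\in\Cant}|\lambda_a(z)-\lambda_{a'}(z)|
+\sup_{b\in[S]}\|p^b_a-p^b_{a'}\|_1 .
\]

\begin{lemma}\label{interlace}
Suppose that $(x,y)\notin R$. For every integer $L\geq1$ and every
$\varepsilon>0$ there is a locally constant map $\bn\mapsto a(\bn)$ from $\Inc$
to $\Av$ such that:
\begin{enumerate}[(a)]
\item $\lambda_{a(\bn)}(x)=0$, $\lambda_{a(\bn)}(y)=L$ and
$\fl(a(\bn))\geq n_0$;
\item $d(a(\bn),a(\bn'))\leq\varepsilon$ whenever $\bn,\bn'$ is interlaced.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h\in{}^m\omega$ and $z\in\Cant$ put
\[
\mu_h(z)=\min\bigl(\{L\}\cup\{i\in\omega\mid(x\rest m,z\rest m,ih)\in S\}\bigr).
\]
Then $\mu_h(x)=0$ by iii). By iv), $\mu_h(z')\leq\mu_h(z)+1$ whenever
$(z\rest m,z'\rest m,h)\in S$. Let $\FF$ consist of the $\subseteq$-minimal $h$
with $(x\rest|h|,y\rest|h|,Lh)\notin S$. For $h\in\FF$ we have $\mu_h(y)=L$ by
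ii), and $h\neq\emptyset$ by iii). Since $(x,y)\notin R$, each element of
$\Baire$ has exactly one initial segment in $\FF$.

For $\beta\in\Baire$ let $\FF_\beta=\{h\in\FF\mid h\leq\beta\rest|h|\}$. This
set is finite, because $\{\gamma\mid\gamma\leq\beta\}$ is compact. Let
$m(\beta)$ be the maximal length of its elements. Every sequence of length
$m(\beta)$ below $\beta\rest m(\beta)$ has an initial segment in $\FF_\beta$,
as one sees by extending it with zeros. Hence $\FF_{\beta'}=\FF_\beta$ whenever
$\beta'$ extends $\beta\rest m(\beta)$.

For $\alpha\leq\beta$ in $\Baire$ define
\[
\lambda_{\alpha,\beta}
=\min\{\mu_h\mid h\in\FF_\beta,\ h\geq\alpha\rest|h|\}.
\]
The set on the right is non-empty, since the initial segment of $\alpha$ in
$\FF$ qualifies. The function $\lambda_{\alpha,\beta}$ has values in
$\{0,\dotsc,L\}$, equals $0$ at $x$ and equals $L$ at $y$. It is non-decreasing
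in $\alpha$ and non-increasing in $\beta$.

If $m\geq m(\beta)$, then $(\alpha\rest m,\lambda_{\alpha,\beta})$ is a
potential. Indeed, let $(z\rest m,z'\rest m,\alpha\rest m)\in S$. By ii),
$(z\rest|h|,z'\rest|h|,h)\in S$ for each $h$ occurring in the minimum. So
$\mu_h(z')\leq\mu_h(z)+1$ for each such $h$, and the inequality passes to the
minimum. It follows that
$\pi^b_{\alpha,\beta}=\pi^b(\alpha\rest m,\lambda_{\alpha,\beta})$ does not
depend on $m\geq m(\beta)$. Note also that, among pairs
$\alpha\leq\beta\leq\beta^*$, both $\lambda_{\alpha,\beta}$ and
$\pi^b_{\alpha,\beta}$ depend only on the first $m(\beta^*)$ coordinates of
$\alpha$ and $\beta$.

Fix an integer $\nu\geq14L^2/\varepsilon$. Split $\omega$ into consecutive
intervals $G_0,G_1,\dotsc$ with $|G_i|=\nu2^i$. For $\bn\in\Inc$ put
\[
\bn[i]=\{n_l\mid l\in G_i\},\qquad \beta^{\bn}(j)=\max\bn[2j+1],\qquad
m=m(\beta^{\bn}).
\]
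Let $a(\bn)$ list the potentials $(\alpha\rest m,\lambda_{\alpha,\beta})$ in
the lexicographic order of the choices, once for each choice of
\[
\alpha(j)\in\bn[2j],\quad\beta(j)\in\bn[2j+1]\qquad(j<m).
\]
The remaining coordinates, chosen in the same way, are irrelevant. The list
$a(\bn)$ is determined by $\bn[0],\dotsc,\bn[2m-1]$, so our map is locally
constant. It clearly satisfies (a).

To prove (b), let $\bn,\bn'$ be interlaced and let $M=m(\beta^{\bn'})$. Note
that $\beta^{\bn}\leq\beta^{\bn'}$. The quantities $\lambda_{a(\bn)}(z)$ and
$p^b_{a(\bn)}$ are the expectations of $\lambda_{\alpha,\beta}(z)$ and
$\pi^b_{\alpha,\beta}$ when the $2M$ coordinates
$\alpha(0),\beta(0),\dotsc,\alpha(M-1),\beta(M-1)$ are independent and the
$i$-th is uniformly distributed in $\bn[i]$. The same holds for $\bn'$. We pass
from $\bn$ to $\bn'$ one coordinate at a time. All the mixed choices that arise
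satisfy $\alpha\leq\beta\leq\beta^{\bn'}$.

Fix every coordinate but the $i$-th, and let that one increase through
$\bn[i]\cup\bn'[i]$. By monotonicity, each $\lambda_{\alpha,\beta}(z)$ has total
variation at most $L$ and changes at most $L$ times. For $b=(z,z',w)$, the
vector $\pi^b_{\alpha,\beta}$ is determined by $\lambda_{\alpha,\beta}(z)$, by
$\lambda_{\alpha,\beta}(z')$, and by the least $j<M$, if any, with
$w(j)>\alpha(j)$. This last item changes at most once. So the vector changes at
most $2L+1$ times, each time by at most $2L$ in norm.

The intervals $[n_l,n'_l]$ with $l\in G_i$ are pairwise disjoint. Hence
replacing $\bn[i]$ by $\bn'[i]$ changes the two expectations by at most
$L/|G_i|$ and $2L(2L+1)/|G_i|$, respectively. Summing over $i$ gives
\[
d(a(\bn),a(\bn'))\leq\frac2\nu\bigl(L+2L(2L+1)\bigr)
\leq\frac{14L^2}{\nu}\leq\varepsilon.\qedhere
\]
\end{proof}

The next lemma is Kalton's argument \cite{Ka}, run along a well-founded tree.

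\begin{lemma}\label{weak}
Let $H$ be a Hilbert space with a fixed orthonormal basis, let
$P\colon\Inc\to H$ be bounded and locally constant, and let $c>0$. Suppose
that, for the projection $Q$ onto any finite set of coordinates,
$\|QP(\bn)\|\leq c$ whenever $n_0$ is large enough. Then there is an interlaced
pair $\bn,\bn'$ with $|\langle P(\bn),P(\bn')\rangle|\leq2c^2$.
\end{lemma}

\begin{proof}
Call a finite increasing sequence $s$ \emph{decided} if $P$ is constant on its
extensions, and then let $v(s)$ be the constant value. The undecided sequences
form a well-founded tree. Fix a non-principal ultrafilter $\mathcal U$ on
$\omega$ and define $v$ on this tree by recursion, as the weak limit
\[
v(s)=\lim_{k\to\mathcal U}v(s^\smallfrown k).
\]
This formula then holds for decided $s$ too. Given $Q$, induction on the tree
shows that $\|Qv(s)\|\leq c$ for all non-empty $s$ whose first entry is large
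enough. Hence $\|Qv(\emptyset)\|\leq c$ for all $Q$, and
$\|v(\emptyset)\|\leq c$.

Choose $n_0<n'_0<n_1<n'_1<\dotsb$ in this order, and let $s,s'$ denote the
parts of $\bn,\bn'$ chosen so far. By the displayed formula, we can make the
$i$-th choice ($i\geq1$) so that it changes $\langle v(s),v(s')\rangle$ by at
most $2^{-i}c^2$. This inner product starts at $\|v(\emptyset)\|^2\leq c^2$,
and it is eventually equal to $\langle P(\bn),P(\bn')\rangle$.
\end{proof}

\section{Construction of rigid nilpotent operators}\label{operators}

We first reduce $R$ to the relation $\preceq$ between sequences of operators.
We then replace each sequence by a single operator, and finally make that
operator rigid without changing its similarity class.

\subsection{Sequences of operators}
Let $\Gamma=(\omega\cup\{\infty\})\times\omega$ and
$H=\ell^2(\Gamma)\otimes\ell^2(\omega)$. For $x\in\Cant$ and $a\in\Av$ define
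$\Lambda^x_a\colon\Gamma\to[0,+\infty]$ by
\[
\Lambda^x_a(k,i)=
\begin{cases}
i+\lambda_a(x)&\text{if }k=\infty,\\
i&\text{if }\fl(a)<k<\infty,\\
+\infty&\text{if }k\leq\fl(a).
\end{cases}
\]
Let $J^x_a$ be the diagonal contraction of $H$ which multiplies
$\delta_\gamma\otimes\delta_n$ by $2^{-\Lambda^x_a(\gamma)}$, where
$2^{-\infty}=0$.

An \emph{edge} is a triple $e=(a,a',r)$ with $a,a'\in\Av$, $r\geq1$ an integer
and $d(a,a')\leq r^{-2}$. Take two copies $H_a,H_a^\flat$ of $H$ for each
$a\in\Av$, and a copy $H_e$ of $H\oplus H$ for each edge $e$. Let $\HH$ be the
orthogonal sum of all these spaces. We consider the following operators on
$\HH$, each extended by $0$ to the other summands:
\begin{itemize}
\item the orthogonal projection onto each summand;
\item $J^x_a$, viewed as a map from $H^\flat_a$ to $H_a$, for $a\in\Av$;
\item $\sigma_e\colon H_e\to H_a$ and $\tau_e\colon H_e\to H_{a'}$, for each
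edge $e=(a,a',r)$, where $\sigma_e(u,v)=u$ and $\tau_e(u,v)=u+v/r$.
\end{itemize}
Enumerate them, in a way independent of $x$, as $\bA^x=(A^x_k)_{k\in\omega}$.
They all have norm at most $2$.

\begin{lemma}\label{families}
The intertwiners from $\bA^x$ to $\bA^y$ correspond bijectively, by
restriction to the summands $H_a$ and $H_a^\flat$, to the families
$(X_a,X^\flat_a)_{a\in\Av}$ of operators on $H$ for which there is $K$ with
\begin{equation}\label{family}
\|X_a\|,\|X^\flat_a\|\leq K,\qquad X_aJ^x_a=J^y_aX^\flat_a,\qquad
\|X_a-X_{a'}\|\leq K/r
\end{equation}
for all $a\in\Av$ and all edges $(a,a',r)$. The correspondence preserves
composition.
\end{lemma}

\begin{proof}
An operator commutes with the projections exactly when it is block diagonal.
The equations $\sigma_eX_e=X_a\sigma_e$ and $\tau_eX_e=X_{a'}\tau_e$ for its
block on $H_e$ have the unique solution
\[
X_e(u,v)=\bigl(X_au,\ r(X_{a'}-X_a)u+X_{a'}v\bigr).
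\]
So the blocks intertwine the given maps and are uniformly bounded if and only
if \eqref{family} holds for some $K$.
\end{proof}

\begin{proposition}\label{reduction}
For all $x,y\in\Cant$, $x\,R\,y\iff\bA^x\preceq\bA^y$.
\end{proposition}

\begin{proof}
Suppose first that $b=(x,y,w)\in[S]$. Extend $p^b_a$ to a vector $\bar p_a$ on
$\omega\cup\{\infty\}$ by setting $\bar p_a(\infty)=\max(0,1-\|p^b_a\|_1)$.
Then $\|\bar p_a\|_1\geq1$, and we put $q_a=\bar p_a/\|\bar p_a\|_1$. Define
$\varphi\colon[0,\infty)\to\ell^2(\omega)$ by
\[
\varphi(j+\theta)=\cos(\pi\theta/2)\,\delta_j+\sin(\pi\theta/2)\,\delta_{j+1}
\qquad(j\in\omega,\ 0\leq\theta<1).
\]
This map is $2$-Lipschitz, and $\varphi(s)$ is a unit vector supported on the
integers at distance less than $1$ from $s$.

To each $\gamma\in\Gamma$ we attach a unit vector
$\xi^\gamma_a\in\ell^2(\Gamma)$. If $\gamma=(k,i)$ with $k$ finite, let
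$\xi^\gamma_a=\delta_\gamma$. If $\gamma=(\infty,i)$, let
$s=\Lambda^x_a(\gamma)=i+\lambda_a(x)$ and
\[
\xi^\gamma_a=\sum_{k\in\omega}\sqrt{q_a(k)}\;\delta_k\otimes\varphi(s)
+\sqrt{q_a(\infty)}\;\delta_\infty\otimes
\varphi\bigl(\max(0,s-\lambda_a(y))\bigr).
\]
In this second case,
\begin{equation}\label{match}
\xi^\gamma_a(\gamma')\neq0\ \Longrightarrow\
|\Lambda^y_a(\gamma')-\Lambda^x_a(\gamma)|\leq2 .
\end{equation}
Indeed, if $\gamma'=(k,j)$ with $k$ finite, then $k>\fl(a)$ by \eqref{mass},
and $\Lambda^y_a(\gamma')=j$ is within $1$ of $s$. If $\gamma'=(\infty,j)$,
then $\|p^b_a\|_1<1$, so $\lambda_a(y)<\lambda_a(x)+2\leq s+2$ by \eqref{mass}.
Either $s\geq\lambda_a(y)$ and $|j+\lambda_a(y)-s|<1$, or $j=0$ and
$0<\lambda_a(y)-s<2$.

Let $(a,a',r)$ be an edge and $\rho=d(a,a')$. Then
$\|\bar p_a-\bar p_{a'}\|_1\leq2\rho$, whence $\|q_a-q_{a'}\|_1\leq4\rho$ and
$\|\sqrt{q_a}-\sqrt{q_{a'}}\|_2\leq2\sqrt\rho$. The arguments of $\varphi$ used
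for $a$ and for $a'$ differ by at most $2\rho$. Therefore
\begin{equation}\label{lip}
\|\xi^\gamma_a-\xi^\gamma_{a'}\|\leq2\sqrt\rho+4\rho\leq6/r
\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

Fix an injection $c\colon\Gamma\times\omega\to\omega$ and define an isometry
$V_a$ of $H$ by
\[
V_a(\delta_\gamma\otimes\delta_n)=\xi^\gamma_a\otimes\delta_{c(\gamma,n)} .
\]
Distinct basis vectors go to orthogonal copies of $\ell^2(\Gamma)$, so
\eqref{lip} gives $\|V_a-V_{a'}\|\leq6/r$ on edges. Define $V_a^{\pm}$ like
$V_a$, except that for $\gamma=(\infty,i)$ each non-zero coordinate
$\xi_a^\gamma(\gamma')$ is multiplied by
$2^{\pm(\Lambda^y_a(\gamma')-\Lambda^x_a(\gamma))}$. By \eqref{match},
$\|V^\pm_a\|\leq4$. Recall that $\Lambda^x_a(k,i)=\Lambda^y_a(k,i)$ for finite
$k$. Evaluating on basis vectors, we get
\[
V_aJ^x_a=J^y_aV^+_a,\qquad J^y_aV_a=V^-_aJ^x_a,\qquad
V_a^*V_a=(V^-_a)^*V^+_a=1 .
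\]
By Lemma~\ref{families}, the family $(V_a,V^+_a)$ gives an intertwiner from
$\bA^x$ to $\bA^y$, and $(V_a^*,(V^-_a)^*)$ gives an intertwiner in the other
direction which is a left inverse of it. So $\bA^x\preceq\bA^y$.

Conversely, suppose that $\bA^x\preceq\bA^y$ but $(x,y)\notin R$. A left
invertible intertwiner gives a family $(X_a,X^\flat_a)$ and a constant $K$
satisfying \eqref{family} and $\|X_au\|\geq\|u\|/K$ for all $a$ and $u$. Choose
integers $L\geq1$ and $r$ with $K2^{-L}\leq1/(2K)$ and $r>K^2$. Apply
Lemma~\ref{interlace} with $\varepsilon=r^{-2}$, and put
\[
P(\bn)=X_{a(\bn)}u_0,\qquad u_0=\delta_{(\infty,0)}\otimes\delta_0 .
\]
Then $1/K\leq\|P(\bn)\|\leq K$. Since $\lambda_{a(\bn)}(x)=0$, we have
$J^x_{a(\bn)}u_0=u_0$, and therefore
\[
P(\bn)=J^y_{a(\bn)}X^\flat_{a(\bn)}u_0 .
\]
By Lemma~\ref{interlace}(a), the diagonal entries of $J^y_{a(\bn)}$ are at most
$2^{-L}$ on the coordinates with $k=\infty$, and they vanish on those with
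$k\leq n_0$. So the hypothesis of Lemma~\ref{weak} holds with $c=1/(2K)$. The
interlaced pair it provides satisfies
\[
\|P(\bn)-P(\bn')\|^2\geq\frac2{K^2}-4c^2=\frac1{K^2}.
\]
But $(a(\bn),a(\bn'),r)$ is an edge, so $\|P(\bn)-P(\bn')\|\leq K/r<1/K$. This
is a contradiction.
\end{proof}

\subsection{From sequences to a single operator}
Let $\KK=\ell^2(\omega,\HH)$. An operator $Y$ on $\KK$ has a matrix $(Y^{ij})$
whose entries are operators on $\HH$. Put
\[
\varepsilon_n=2^{-n^2},\qquad D=\diag(\varepsilon_n),\qquad
D_+=\diag(\varepsilon_{n+5}).
\]
Fix a map $\kappa$ from the odd numbers to $\omega$ which takes every value
infinitely often.

Let $\bA$ be a bounded sequence of operators on $\HH$. Define $N=N(\bA)$ on
$\KK$ by
\[
N^{j+1,j}=N^{j+3,j}=1,\qquad N^{j+5,j}=A_{\kappa(j)}\qquad(j\text{ odd}),
\]
all other entries being $0$. It maps the odd components into the even ones and
vanishes on the even ones, so $N^2=0$. Define $B=B(\bA)$ by
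$B^{ij}=(\varepsilon_{j+5}/\varepsilon_i)(1+N)^{ij}$. Non-zero entries occur
only for $j\leq i\leq j+5$, so $B$ is bounded. It is injective because
\begin{equation}\label{B}
DB=(1+N)D_+ .
\end{equation}
Finally, define an operator on $\KK\oplus\KK\oplus\KK$ by
\[
T(\bA)=\begin{pmatrix}0&D^2&0\\0&0&B\\0&0&0\end{pmatrix}.
\]
Its cube is $0$. Its kernel is the first summand, and the kernel of its square
is the sum of the first two.

\begin{lemma}\label{single}
For bounded sequences $\bA,\bA'$ of operators on $\HH$,
\[
\bA\preceq\bA'\iff T(\bA)\preceq T(\bA').
\]
\end{lemma}

\begin{proof}
If $X$ is an intertwiner from $\bA$ to $\bA'$, then applying $X$ in every
component gives an intertwiner from $T(\bA)$ to $T(\bA')$. This proves the
forward implication.

For the converse, write $N',B'$ for $N(\bA'),B(\bA')$, and let $Y$ be any
intertwiner from $T(\bA)$ to $T(\bA')$. It preserves the two kernels just
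described, so it is block upper triangular. Its diagonal blocks satisfy
\[
Y_1D^2=D^2Y_2,\qquad Y_2B=B'Y_3 .
\]
By the first equation we may define
\[
Z^{ij}=\frac{\varepsilon_i}{\varepsilon_j}Y_2^{ij}
=\frac{\varepsilon_j}{\varepsilon_i}Y_1^{ij}.
\]
Using one expression for $i\geq j$ and the other for $i\leq j$, we obtain
\begin{equation}\label{decay}
\|Z^{ij}\|\leq2^{-|i^2-j^2|}\,\|Y\| .
\end{equation}
So these are the entries of a bounded operator $Z$, and $ZD=DY_2$. Put
$X_n=Z^{nn}$.

By \eqref{B}, $Z(1+N)D_+=DY_2B=DB'Y_3=(1+N')D_+Y_3$. Hence
\[
(1-N')Z(1+N)D_+=D_+Y_3 .
\]
Let $j$ be odd and $i\in\{j+1,j+3,j+5\}$. The last equation shows that the
$(i,j)$ entry of $(1-N')Z(1+N)$ has norm at most
$\|Y\|\varepsilon_{i+5}/\varepsilon_{j+5}\leq4^{-j}\|Y\|$. The diagonal part of
$Z$ contributes $X_iN^{ij}-N'^{\,ij}X_j$ to this entry. The remainder is a sum
of at most $16$ terms. Each is a product of uniformly bounded operators and one
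entry $Z^{lk}$ with $l\neq k$ and $l,k\geq j-4$, so each is $O(4^{-j})$ by
\eqref{decay}. Thus, for odd $j$, the three norms
\[
\|X_{j+1}-X_j\|,\qquad\|X_{j+3}-X_j\|,\qquad
\|X_{j+5}A_{\kappa(j)}-A'_{\kappa(j)}X_j\|
\]
are $O(4^{-j})$. The first two estimates show that $X_n$ converges in norm to
some $X$. The third, applied along the $j$ with $\kappa(j)=k$, gives
$XA_k=A'_kX$.

Now let $Y'$ be an intertwiner from $T(\bA')$ to $T(\bA)$ with $Y'Y=1$, and
define $Z'$, $X'_n$, $X'$ from $Y'$ in the same way. Triangularity gives
$Y'_2Y_2=1$, so $Z'ZD=D$ and $Z'Z=1$. Taking the $(n,n)$ entry,
\[
X'_nX_n+\sum_{k\neq n}Z'^{\,nk}Z^{kn}=1 .
\]
By \eqref{decay} the sum tends to $0$ in norm. Hence $X'X=1$ and
$\bA\preceq\bA'$.
\end{proof}

\subsection{Rigidity}
Fix a unilateral shift $\Theta$ of multiplicity one on $\HH$. Let $C$ be the
operator on $\KK$ whose only non-zero entries are $C^{n+1,n}=1$, for
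$n\in\omega$, and $C^{2,0}=\Theta$. Then $W=5+C+C^*$ is positive and
invertible. For $x\in\Cant$ put $t(x)=1+\sum_nx(n)3^{-n}$ and
\[
T_x=\begin{pmatrix}0&D^2&t(x)D^2W\\0&0&B(\bA^x)\\0&0&0\end{pmatrix}.
\]
We identify $\KK\oplus\KK\oplus\KK$ with $\ell^2$ once and for all. The
operators $T_x$ are uniformly bounded and their matrix coefficients are
continuous in $x$, so $x\mapsto T_x$ is Borel. Also $T_x^3=0$.

\begin{lemma}\label{rigid}
\begin{enumerate}[1)]
\item $T_x\approx T(\bA^x)$ and $T_x\approx T_x\oplus T_x$.
\item If $U$ is unitary and $UT_x=T_yU$, then $x=y$ and $U$ is a scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
1) We have $T_x=G^{-1}T(\bA^x)G$ for
$G(k_1,k_2,k_3)=(k_1,k_2+t(x)Wk_3,k_3)$. Every operator in $\bA^x$ acts as the
identity on the tensor factor $\ell^2(\omega)$ of $H$. The same is then true of
$T(\bA^x)$, so $T(\bA^x)\cong T(\bA^x)\oplus T(\bA^x)$.

2) The kernels of $T_x$ and $T_x^2$ are again the first summand and the sum of
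the first two. Since $U$ maps each onto itself, it is block diagonal, with
unitary blocks $U_1,U_2,U_3$. These satisfy
\[
U_1D^2=D^2U_2,\qquad t(x)\,U_1D^2W=t(y)\,D^2WU_3 .
\]
By uniqueness of the polar decomposition, the first equation says that
$U_1=U_2$ and that $U_1$ commutes with $D^2$. Cancelling $D^2$ in the second
gives $t(x)U_1W=t(y)WU_3$. Taking norms, $t(x)=t(y)$, so $x=y$. The polar
decomposition now shows that $U_1=U_3$ and that $U_1$ commutes with $W$.

As $U_1$ commutes with $D^2$, it is diagonal on $\KK$. The entries
$W^{n+1,n}=1$ force all its diagonal entries to be the same unitary. The entry
$W^{2,0}$ forces this unitary to commute with $\Theta$, hence with $\Theta^*$.
Since $\Theta$ is irreducible, it is a scalar.
\end{proof}

\section{The main theorem}\label{secmain}

\begin{theorem}\label{main}
Let $R$ be an analytic quasi-order on a standard Borel space. There is a Borel
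set $\BB\subseteq\{T\in B(\ell^2)\mid T^3=0\}$, invariant under unitary
equivalence, such that
\[
R\sim_B{\preceq}\rest\BB\qquad\text{and}\qquad E_R\sim_B{\approx}\rest\BB .
\]
Thus $(\preceq,\cong)$ is invariantly universal for analytic quasi-orders, and
$(\approx,\cong)$ for analytic equivalence relations. In particular, $\preceq$
and $\approx$ are complete, even on the operators with $T^3=0$.
\end{theorem}

\begin{proof}
Leaving aside the empty space, we may pull $R$ back along a Borel surjection
with a Borel right inverse, and so assume that it lives on $\Cant$. Let $T_x$
be the operators of Section~\ref{operators}. By Proposition~\ref{reduction} and
Lemmas~\ref{single} and~\ref{rigid},
\[
x\,R\,y\iff T_x\preceq T_y .
\]
Similar operators are $\preceq$-equivalent. Conversely,
$T_x\preceq T_y\preceq T_x$ implies $T_x\approx T_y$ by Lemmas~\ref{pel}
and~\ref{rigid}. So
\[
x\,E_R\,y\iff T_x\approx T_y .
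\]
Let $\BB$ be the closure of $\{T_x\mid x\in\Cant\}$ under unitary equivalence.

\begin{claim}
The set $\BB$ is Borel, and there is a Borel map $g\colon\BB\to\Cant$ with
$T\cong T_{g(T)}$ for all $T\in\BB$.
\end{claim}

We argue as in \cite[Theorem 4.2]{CMM}. By Lemma~\ref{rigid}, every $T_x$ has
the same stabilizer in the unitary group, namely the scalars. Let $\mathcal V$
be the Borel set of unitaries $U$ such that the first non-zero coordinate of
$U\delta_0$ is real and positive. It meets each coset of the scalars exactly
once. The Borel map
\[
\Cant\times\mathcal V\to B(\ell^2),\qquad(x,U)\mapsto UT_xU^*,
\]
therefore has range $\BB$, and it is injective by Lemma~\ref{rigid}. By the
Luzin--Souslin theorem \cite[Corollary 15.2]{Ke}, its range and its inverse are
Borel. The first coordinate of the inverse is the map $g$ of the claim.

Now $x\mapsto T_x$ reduces $R$ to ${\preceq}\rest\BB$ and $E_R$ to
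${\approx}\rest\BB$, while $g$ gives both reductions in the opposite direction.
\end{proof}

\begin{remark}\label{square}
The exponent cannot be lowered to $2$. If $T^2=0$, consider the injective
operator $T_0\colon(\ker T)^\perp\to\ker T$ induced by $T$. A block computation
shows that $T\approx T'$ if and only if $XT_0=T'_0Y$ for some invertible $X,Y$.
By a theorem of K\"othe (see \cite[\S3]{FW}), this amounts to two conditions.
First, $\ker T\cap\ker T^*$ and $\ker T'\cap\ker T'^*$ have the same dimension.
Second, there is $k$ such that, for all integers $i<j$, the rank of the
spectral projection of $|T|$ for $(2^i,2^j]$ is at most that of $|T'|$ for
$(2^{i-k},2^{j+k}]$, and vice versa. Both conditions are Borel.
\end{remark}

\section{Applications}

\subsection{Similarity orbits and complete invariants}

\begin{corollary}
There is an operator $T$ with $T^3=0$ whose similarity orbit is not Borel.
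Consequently, similarity is not a Borel relation, and it is not Borel reducible
to the orbit equivalence relation of any Borel action of a Polish group.
\end{corollary}

\begin{proof}
Let $A\subseteq\Cant$ be analytic and not Borel. Apply Theorem~\ref{main} to
the equivalence relation whose classes are $A$ and the singletons outside $A$.
For $x_0\in A$, the preimage of the orbit of $T_{x_0}$ under $x\mapsto T_x$ is
$A$. The last assertion holds because the orbits of a Borel action of a Polish
group are Borel \cite[Theorem 15.14]{Ke}.
\end{proof}

So no Borel assignment of complete similarity invariants can take as its values
countable structures up to isomorphism, operators up to unitary equivalence, or
separable $C^*$-algebras up to isomorphism. In each of these cases the
equivalence classes are Borel. Combining Theorem~\ref{main} with the main
result of \cite{FLR} gives an exact comparison.

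\begin{corollary}
Similarity of operators on $\ell^2$ is Borel bireducible with isomorphism of
separable Banach spaces.
\end{corollary}

The map $T\mapsto z+\eta T$, with $\eta\neq0$, preserves and reflects
similarity, and the operators $T_x$ are uniformly bounded. Hence similarity is
also complete on strict contractions, on invertible operators, and on the
solutions of $p(T)=0$ for any polynomial $p$ with a root of multiplicity at
least $3$.

\subsection{Systems of four subspaces}
Two quadruples of closed subspaces of a Hilbert space are \emph{isomorphic} if
a bounded invertible operator carries the first to the second. In finite
dimension they were classified by Gelfand and Ponomarev; the infinite
dimensional problem is studied in \cite{EW}. We code subspaces by their
orthogonal projections.

\begin{corollary}
Isomorphism of quadruples of closed subspaces of $\ell^2$ is a complete
analytic equivalence relation.
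\end{corollary}

\begin{proof}
The relation is clearly analytic. Following \cite{EW}, associate with $T$ the
subspaces $\ell^2\oplus0$, $0\oplus\ell^2$, the diagonal, and the graph of $T$
in $\ell^2\oplus\ell^2$. This assignment is Borel. An invertible operator
preserves the first three subspaces exactly when it has the form $X\oplus X$.
It then carries the graph of $T$ to that of $T'$ exactly when $XT=T'X$.
\end{proof}

\section{Open problems}

Our operators have infinite multiplicity, and this is used both in
Proposition~\ref{reduction} and in the appeal to Lemma~\ref{pel}. They are far
from compact.

\begin{question}
Is similarity of compact operators Borel? Is it a complete analytic equivalence
relation?
\end{question}

By \cite{ADF}, nilpotent operators fall into countably many quasi-similarity
classes, so our construction says nothing about that relation.

\begin{question}
What is the complexity of quasi-similarity of bounded operators?
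\end{question}

Finally, the set $\BB$ in Theorem~\ref{main} is invariant only under unitary
equivalence. The coarsest natural choice would be similarity itself.

\begin{question}
Is the pair $(\preceq,\approx)$ invariantly universal?
\end{question}

\end{document}
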